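\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\Zp{\mathbb{Z}_p}\def\FF{\mathbb{F}}
\def\La{\Lambda}\def\q{\mathfrak{q}}\def\GG{\mathfrak{G}}\def\XX{\mathfrak{X}}
\def\cS{\mathcal{S}}\def\cI{\mathcal{I}}\def\bX{\overline{X}}
\def\ab{\mathrm{ab}}\def\cyc{\mathrm{cyc}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sha}{Sha}\DeclareMathOperator{\Sel}{Sel}

\begin{document}
\title[Iwasawa theory of totally real fields]{Iwasawa theory of totally real fields:\\ from the main conjecture to the Iwasawa module itself}
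\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-commutative main conjecture for totally real fields describes a class in a Grothendieck group. For odd $p$ we go from the class to the module. After removal of an explicit local submodule, the Iwasawa module with its full Galois action is recovered from the first derivatives of the $p$-adic zeta function in tame directions. The higher derivatives give all its Fitting ideals over the cyclotomic Iwasawa algebra. We also prove the main conjecture for every prime, including $p=2$, and in every dimension, with no hypothesis on $\mu$-invariants, and we show that it has exactly one compatible family of solutions.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Introduction}

Following a strategy of Burns and Kato, Hara \cite{Ha} proved the main conjecture of \cite{CFKSV} for totally real extensions whose Galois group is the product of $\Zp$ with the unitriangular group of degree $4$ over $\FF_p$. He assumed $p\geq5$ and $\mu=0$. Ritter and Weiss \cite{RW3}, Kakde \cite{Ka} and Burns \cite{Bu} then treated all $p$-adic Lie groups, for odd $p$ and still under $\mu=0$. Johnston and Nickel \cite{JN} removed the last hypothesis for one-dimensional groups with an abelian Sylow $p$-subgroup. For $p=2$ the abelian case is known (see \cite[\S1.2]{DKS}), and \cite{RoW} gives numerical evidence.

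This paper strengthens Hara's theorem in two ways. It removes his three hypotheses, and it supplements the equality in $K_0$ by a description of the Iwasawa module up to isomorphism.

Let $p$ be any prime and $F$ a totally real field of degree $n$. We call $(F^\infty,\Sigma)$ \emph{admissible} if $\Sigma$ is a finite set of finite primes of $F$, and $F^\infty\supseteq F^{\cyc}$ is a totally real Galois extension of $F$, unramified outside $\Sigma$, whose group $G$ is a $p$-adic Lie group. Put $\La=\Zp[[G]]$. Let $X$ be the Galois group of the maximal totally real abelian pro-$p$ extension of $F^\infty$ unramified outside $\Sigma$. Let $C$ be the usual complex with $H^{-1}(C)=X$ and $H^0(C)=\Zp$ (\S1.1).

Since $X$ is not known to be torsion for the Ore sets $S\subseteq S^*$ of \cite{CFKSV}, we also use a larger localization. Let $\cS$ be the set of square matrices over $\La$ whose determinant is non-zero on the cyclotomic deformation of every Artin representation of $G$. Let $\La_{\cS}$ be the ring obtained by inverting them universally. Elements of $K_1(\La_{\cS})$ are evaluated through these deformations, as in \cite{CFKSV}.

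\begin{thm}\label{A}
Let $p$ be any prime and let $(F^\infty,\Sigma)$ be admissible.
\begin{enumerate}
\item There is $\xi\in K_1(\La_{\cS})$ such that $\partial\xi=-[C]$ and
\begin{equation}\label{interp}
\xi(\rho\otimes\kappa^k)=2^{-n\dim\rho}L_\Sigma(1-k,\rho)
\end{equation}
for all Artin representations $\rho$ of $G$ and all even $k>0$ divisible by $p-1$. If $X$ is $S$-torsion or $S^*$-torsion, the same holds in $K_1(\La_S)$ or $K_1(\La_{S^*})$ respectively.
\item As $(F^\infty,\Sigma)$ varies, there is exactly one compatible family of trivializations of $C$ $($\S1.2$)$ whose characteristic elements satisfy \eqref{interp}.
\end{enumerate}
\end{thm}

For odd $p$, multiplication by the unit $2^n$ gives the normalization of \cite{Ha}. Thus (1) contains Hara's theorem.

For the second theorem, let $p$ be odd and let $F^\infty=K^{\cyc}$ with $K/F$ finite Galois. All one-dimensional admissible extensions, among them those of \cite{Ha}, have this form, and the others are unions of such fields. Let $\gamma$ generate $\Gal(F^\infty/K)$. Put $t=\gamma-1$ and $R=\Zp[[t]]$, and let $\psi\colon G_K\to R^\times$ be the tautological character. Each prime $w$ of $F^\infty$ above $\Sigma$ with $\mu_p\subset F^\infty_w$ contributes a copy of $\Zp(1)$ to $X$ (\S6.1). Let $P$ be the sum of these copies, $f_P\in R$ its characteristic polynomial, and
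\[
\bX=X/P .
\]
In particular $\bX=X$ if there is no such prime.

A \emph{tame system} of length $s$ and level $m$ consists of distinct primes $\q_1,\dots,\q_s$ of $K$ outside $\Sigma$ and characters $\eta_i\colon G_K\to\Z/p^m$. We require that $\eta_i$ be unramified outside $\q_i$, take the value $1$ on the tame generator $\tau_{\q_i}$ (\S0.3), and vanish on the decomposition groups at $\Sigma$ and at the other $\q_j$. Its \emph{derivative} is
\begin{equation}\label{delta}
\delta(\eta_1,\dots,\eta_s)=t^{1-s}\int\eta_1\cdots\eta_s\,\psi\;d\lambda\ \in\ t^{-s}R/p^m ,
\end{equation}
where $\lambda$ is the zeta pseudomeasure of $K$ for $\Sigma\cup\{\q_1,\dots,\q_s\}$. For $s=0$ this is the reduction of $f=t\int\psi\,d\lambda\in R$, the numerator of the $p$-adic zeta function of $K$. Finally, let $N\subset G_K$ be the subgroup fixing all $p$-power roots of all elements of $K$.

\begin{thm}\label{B}
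Let $p$ be odd and $F^\infty=K^{\cyc}$.
\begin{enumerate}
\item Let $\sigma\in N$. There are tame systems $(\q,\eta)$ of length one whose levels tend to infinity and whose Frobenius elements tend to $\sigma$. Along any such sequence, $\delta(\eta)$ converges modulo $fR$ to an element $\delta(\sigma)\in R/fR$ depending only on $\sigma$.

The group of periods $N^\delta=\{\sigma\in N\mid \delta(\sigma\sigma')=\delta(\sigma')\text{ for all }\sigma'\in N\}$ is normal in $G_F$, the quotient $N/N^\delta$ is abelian, and restriction induces an isomorphism of $\La$-modules
\[
(N/N^\delta)^+\xrightarrow{\ \simeq\ }\bX .
\]
Here $+$ denotes the part fixed by complex conjugation.
\item For every $s\geq0$, the limit points as $m\to\infty$ of the derivatives of tame systems of length at most $s$ generate the ideal $f_P\cdot\Fitt^R_s(\bX)$.
\end{enumerate}
\end{thm}

By (1), the zeta values determine the field cut out by $\bX$. Part (2) for $s=0$ is the classical main conjecture for $K$. Kurihara \cite{Ku} obtained a formula of type (2) for the $\chi$-components of class groups, assuming that $\chi$ is not the Teichm\"uller character, that there are no trivial zeros and that $\mu=0$. Our module corresponds under reflection to the excluded Teichm\"uller component. We allow trivial zeros, and we assume neither $\mu=0$ nor Leopoldt's conjecture.

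We do not prove that $\mu=0$, and uniqueness is asserted only for families. Theorem \ref{B} does not cover $p=2$, and it does not give the class of $X$ as an extension of $\bX$ by $P$.

Both proofs deform a presentation matrix $\Theta$ of the Iwasawa module by tamely ramified characters. For Theorem \ref{A}, the abelian case shows that the quotients of the abelian zeta functions by the determinants of $\Theta$ are units. We have to show that these units satisfy certain congruences. Numerators and denominators do satisfy them, but if $\mu>0$ the denominators vanish modulo $p$ and cannot be cancelled. After a suitable deformation they vanish only to bounded order, and this is enough. For Theorem \ref{B}, each auxiliary prime adds a row and a column to $\Theta$, and we identify both in terms of its Frobenius element.

Several ideas come from earlier work. The congruences are a ring-theoretic form of the M\"obius--Wall congruences of \cite{RW2,RW3}. The induction in \S2 is modelled on \cite{Ol,RW3}, and \S3 adapts \cite{RW2}. The idea of enlarging the field until a zero divisor can be cancelled occurs, for Euler factors, in \cite{BBDS,DKS}. The passage to higher dimension by compactness is due to Burns \cite{Bu}, and the uniqueness argument to Fukaya--Kato \cite{FK} and Witte \cite{Wi}. Up to the power of $t$, \eqref{delta} is the Kolyvagin derivative used in \cite{Ku}. The calculation in \S6 is analogous to those for Alexander matrices of links (see \cite{Mo}).

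\subsection{Overview}

In \S1 we construct $\Theta$ and recall the abelian main conjecture. In \S2 we determine the image of the theta map of a finite group. The congruences among pseudomeasures are proved in \S3, and the deformations are constructed in \S4. Theorem \ref{A} is proved in \S5. Theorem \ref{B} is proved in \S6, which depends only on \S1.

\subsection{Notation}

We write $\La(U)=\Zp[[U]]$ for a profinite group $U$, and $\Ver$ for the transfer. Put $\Gamma=\Gal(F^{\cyc}/F)$ and identify $\La(\Gamma)$ with $\Zp[[T]]$. The cyclotomic character is $\kappa$. Modules are left modules, the rows of a presentation matrix are the relations, and ${}^\vee$ is the Pontryagin dual.

Let $\GG=\GG_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$ and infinity. Let $F_\Sigma$ be the maximal totally real subfield of that extension, and $\Pi=\Pi_\Sigma=\Gal(F_\Sigma/F)$. The subgroup of $H^i(\GG,M)$ of classes that are locally trivial at $\Sigma$ is $\Sha^i(M)$.

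We fix a generator of $\Zp(1)$. A prime $v\nmid p$ always comes with a chosen extension to $\overline\Q$. Then $\sigma_v$ is an arithmetic Frobenius element, and $\tau_v$ is an inertia element which the tame character sends to the fixed generator.

\section{Basic results of non-commutative Iwasawa theory}

\subsection{The complex}

\begin{prop}\label{facts}
Let $(F^\infty,\Sigma)$ be admissible.
\begin{enumerate}
\item $\mathrm{cd}_p\Pi\leq2$. For odd $p$, the groups $\Pi$ and $\GG$ have the same cohomology in $p$-primary $\Pi$-modules.
\item $H_2(\Gal(F_\Sigma/F^\infty),\Zp)=0$, and $X$ is finitely generated over $\La$. If $G$ has an open subgroup $Z\cong\Zp$, then $X$ is $\La(Z)$-torsion.
\item For $\Sigma'\supseteq\Sigma$, the kernel of $X_{\Sigma'}\twoheadrightarrow X_\Sigma$ is $\bigoplus_{v\in\Sigma'\setminus\Sigma}\La/\La(\sigma_v-Nv)$, with generators $\tau_v$. If one allows the real places to ramify instead, the kernel is $(\La/2)^n$.
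\end{enumerate}
\end{prop}

These are standard results on restricted ramification. Part (2) is the weak Leopoldt theorem, and (3) follows from (2) and the number-theoretic Riemann existence theorem. See \cite[\S\S10.3--10.6, 11.3]{NSW}, and \cite{Sc} for $p=2$.

Let $I_\Pi$ be the augmentation ideal of $\La(\Pi)$, and put $\cI=\La\,\widehat\otimes_{\La(\Pi)}I_\Pi$. Write $[x]\in\cI$ for the class of $x-1$. Then $[xy]=[x]+x[y]$, and $\Hom_\La(\cI,M)$ is the group of cocycles $\Pi\to M$. By Proposition \ref{facts} (1) and (2), $\cI$ has projective dimension at most one, and
\[
C:=\La\,\widehat\otimes^{\mathbb L}_{\La(\Pi)}\Zp\simeq[\cI\to\La].
\]
For odd $p$ this is the complex of \cite{Ha}. Choose $g\in\Pi$ with non-trivial image in $\Gamma$, and put $Y=\cI/\La[g]$. Since $1-g$ is not a zero divisor, $C$ is an extension of $Y[1]$ by $\La/\La(1-g)$.

\begin{lem}\label{pres}
There is an exact sequence $0\to\La^d\xrightarrow{\Theta}\La^d\to Y\to0$ with $\Theta\in\cS$.
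\end{lem}

\begin{proof}
As $\La[g]$ is free, $Y$ has projective dimension at most one. So the kernel $L$ of a surjection $\La^d\to Y$ is projective. By Proposition \ref{facts} (2), this resolution stays exact, with torsion cokernel, over every one-dimensional admissible quotient of $G$. Hence $L\to\La^d$ is generically bijective on the cyclotomic deformation of each Artin representation. In particular, for $U$ open, normal and pro-$p$, the projective $\Zp[G/U]$-module $L_U$ has the character of a free module of rank $d$. It is therefore free \cite[\S16.1]{Se}, and so is $L$.
\end{proof}

\subsection{Characteristic elements}

A \emph{trivialization} of $C$ is an isomorphism of its determinant \cite[\S1.2]{FK} with the unit object. Lemma \ref{pres} provides one. The trivializations form a torsor under $K_1(\La)=\varprojlim K_1(\Zp[G/U])$, a profinite quotient of $\La^\times$ \cite[\S1.5]{FK}. Each of them gives a \emph{characteristic element} in $K_1(\La_{\cS})$. The characteristic elements are the solutions of $\partial\xi=-[C]$, namely
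\begin{equation}\label{char}
[x]\,[\Theta]\,[1-g]^{-1}\qquad(x\in\La^\times).
\end{equation}
If $X$ is $S$-torsion or $S^*$-torsion, then $\Theta$ and $1-g$ are invertible over $\La_S$ or $\La_{S^*}$, and the same description applies there.

Trivializations, and hence characteristic elements, can be transported in three ways.
\begin{itemize}
\item[(F1)] To an admissible quotient of $G$, by base change.
\item[(F2)] To an open subgroup $U$ of $G$, since $C|_U$ is the complex attached to the base field $F_U=(F^\infty)^U$.
\item[(F3)] Between $\Sigma$ and $\Sigma'\supseteq\Sigma$, by Proposition \ref{facts} (3). We resolve the term at $v$ by $1-\sigma_v/Nv$, so that characteristic elements are multiplied by this Euler factor. Other choices of $\sigma_v$ and $\tau_v$ change this resolution by the same unit in both degrees, which has no effect.
\end{itemize}
A family is \emph{compatible} if it is preserved by (F1) and (F3).

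For $U$ open in $G$, let $\theta_U(\Theta)\in\La(U^{\ab})$ be the determinant, over $\La(U^{\ab})$, of $\Theta$ viewed as a $\La(U)$-linear map. Then $\chi(\theta_U(\Theta))=\det(\Ind_U^G\chi)(\Theta)$ for all characters $\chi$ of $U^{\ab}$.

\subsection{The abelian case}

For abelian $G$, let $\lambda$ be $2^{-n}$ times the zeta pseudomeasure of Deligne--Ribet and Serre. Thus $(1-h)\lambda\in\La$ for all $h\in G$. If $k\geq1$, $\chi$ has finite order and $\chi\kappa^k$ factors through $G$, then $\chi\kappa^k(\lambda)=2^{-n}L_\Sigma(1-k,\chi)$ (see \cite{DR} and \cite[\S1]{RW2}). For general $G$, let $\lambda_U$ be the corresponding pseudomeasure of $F_U$ on $U^{\ab}$.

We need the following consequence of \cite[Theorem 1]{DKS}, which holds for every $p$. Let $H/F$ be a finite abelian CM extension, with complex conjugation $c$ and set of ramified finite primes $\Sigma$. Let $\mathfrak t\notin\Sigma$ have residue characteristic greater than $n+1$. Let $H_{\mathfrak t}^\times$ be the group of elements congruent to $1$ above $\mathfrak t$, and put
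\[
\Sel(H)=\Hom(H_{\mathfrak t}^\times,\Z)\Big/\prod_{w\nmid\Sigma\cup\{\mathfrak t\}}\Z\cdot\mathrm{ord}_w .
\]
This is the transpose of the Ritter--Weiss module of \cite{DKS}. Its Fitting ideal over $\Zp[\Gal(H/F)]/(1+c)$ is generated by the element whose value at each odd $\chi$ is $(1-\chi(\mathfrak t)N\mathfrak t)L_\Sigma(0,\chi)$.

The next theorem is due to Johnston--Nickel \cite{JN} for odd $p$, and a version for all $p$ is due to Kurihara (see \cite[\S1.2]{DKS}). We include the deduction to fix the normalization.

\begin{thm}\label{abelian}
If $G$ is abelian, then $(1-g)\lambda\in\La^\times\det\Theta$.
\end{thm}

\begin{proof}
By \eqref{char} the assertion does not depend on $g$. By (F1) and (F3) we may assume that $F^\infty$ is the real subfield of $H_\infty=F^\infty(\mu_{p^\infty})$ and that $\Sigma$ is the set of ramified primes. Take $g=\sigma_{\mathfrak t}$. Define $\widetilde Y$ like $Y$, using $\GG$ and $\Gal(H_\infty/F)$.

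Let $H\subset H_\infty$ be finite and large. Kummer theory and Shapiro's lemma identify $\Hom(\Sel(H),\Z/p^m)$ with the group of cocycles $\GG\to\Ind_H^F\mu_{p^m}$ that vanish at $g$. Hence $\Sel(H)\otimes\Zp=\widetilde Y(-1)_{\Gal(H_\infty/H)}$. In the limit, the Fitting ideal of the $\La$-module $\widetilde Y/(1-c)$ is generated by $2^n(1-g)\lambda$. By Proposition \ref{facts} (3), this module is an extension of $Y$ by $(\La/2)^n$. So the same ideal is generated by $2^n\det\Theta$.
\end{proof}

\section{The image of the theta map}

\subsection{A ring of congruences}

Let a finite $p$-group $Q$ act on a profinite abelian group $A$. A finite $Q$-set $\Omega$ with a $Q$-map $w\colon\Omega\to A$ has \emph{marks} $m_H=\sum_{x\in\Omega^H}w(x)\in\La(A)$, one for each subgroup $H\leq Q$. Let
\[
B(Q,A)\subseteq\prod_{H\leq Q}\La(A)
\]
be the closed $\Zp$-span of the vectors $(m_H)_H$. Products of $Q$-sets show that it is a subring. If $Q$ acts trivially on $D$, then $B(Q,A\times D)=B(Q,A)[[D]]$. For finite $A$ and $(m_H)\in B(Q,A)$, the orbit-counting formula gives:
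\begin{equation}\label{CF}
\text{the coefficient of each }a\in A^Q\text{ in }\textstyle\sum_{q\in Q}m_{\langle q\rangle}\text{ is divisible by }|Q|.
\end{equation}

Suppose now that $A$ is open and normal in a profinite group $G$, and $Q=G/A$. Given $x_U\in\La(U^{\ab})$ for $A\leq U\leq G$, put $m(x)=(\Ver_U^Ax_U)_{U/A}$. For a square matrix $\Theta$, define $m(\Theta)$ by taking $x_U=\theta_U(\Theta)$.

\begin{lem}\label{wall}
$m(\Theta)\in B(Q,A)$ for every square matrix $\Theta$ over $\La(G)$.
\end{lem}

\begin{proof}
By continuity we may assume that $G$ is finite and that $\Theta$ has entries in $\Z[G]$. Adjoin a central indeterminate $t$, with $\Ver_U^At=t^{[U:A]}$. It suffices to show that the coefficients of the polynomial $m(1-t(1-\Theta))$ lie in $B(Q,A)$.

Elementary operations over $\Z[G][[t]]$ make this matrix diagonal. Each diagonal entry is a convergent product of factors $(1-t^jh)^{\pm1}$ with $h\in G$. So it is enough to treat $(1-t^jh)^{-1}$.

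Let $e$ be the order of $h$ in $Q$. Give the $Q$-set $\Omega=A\backslash G/\langle h\rangle$ the weights $w(x)=t^{je}xh^ex^{-1}$. We have
\[
\theta_U(1-t^jh)=\prod_{x\in U\backslash G/\langle h\rangle}(1-t^{je_x}xh^{e_x}x^{-1}),
\]
where $e_x$ is the length of the $\langle h\rangle$-orbit of $Ux$. The transfer to $A$ of $t^{je_x}xh^{e_x}x^{-1}$ is the product of the weights over the $U/A$-orbit of $x$ in $\Omega$. Thus $m_H(1-t^jh)^{-1}$ is the sum of the weights of the $H$-invariant finite multisets in $\Omega$. In each degree in $t$, this is the mark of a finite weighted $Q$-set.
\end{proof}

\subsection{The criterion}

For $G$ finite and $x\in\Zp[G]^\times$, let $\Det x$ be the function $\rho\mapsto\det\rho(x)$ on virtual characters. A function on the characters of $G$ gives one on the characters of any subquotient, by inflation and induction.

\begin{thm}\label{crit}
Let $G$ be finite, and let $u$ be a homomorphism from its group of virtual characters to $\overline\Q_p^\times$. Then $u\in\Det\Zp[G]^\times$ if and only if the following conditions hold.
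\begin{enumerate}
\item[(a)] For each subgroup $U$, there is $u_U\in\Zp[U^{\ab}]^\times$ with $\chi(u_U)=u(\Ind_U^G\chi)$ for all linear characters $\chi$ of $U$.
\item[(b)] $m(u)\in B(E/A,A)$ for each $p$-elementary subquotient $E$ of $G$ and each abelian normal subgroup $A\leq E$ of $p$-power index.
\end{enumerate}
\end{thm}

We use the integral logarithm \cite[Theorems 6.2, 6.6, 7.4]{Ol}. Let $O$ be finite and unramified over $\Zp$, and let $W$ be a finite $p$-group. Let $\varphi$ be the Frobenius-semilinear endomorphism of $O[\Conj W]$ induced by $h\mapsto h^p$. Then $\Gamma_W=(1-\varphi/p)\log$ maps $K_1(O[W])$ onto the kernel of a homomorphism $O[\Conj W]\to\{\pm1\}\times W^{\ab}$ that factors through $O[W^{\ab}]$. The kernel of $\Gamma_W$ is $\mu(O)\times W^{\ab}\times SK_1(O[W])$.

\begin{proof}
Necessity follows from Lemma \ref{wall}. In proving sufficiency, we may therefore multiply $u$ by elements of $\Det\Zp[G]^\times$.

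\emph{Step 1: $p$-elementary groups.} Let $G=W\times W'$, with $W$ a $p$-group and $W'$ cyclic of order prime to $p$. Put $O=\Zp[W']$, a product of unramified rings, and write $u_U$ for $u_{U\times W'}$. We use induction on $|W|$. The abelian case is (a).

Otherwise choose a central element $z\in[W,W]$ of order $p$. Units lift, so by induction we may assume that $u$ is trivial on the characters of $G/\langle z\rangle$. Define $\ell\in O[1/p][\Conj W]$ by $\rho(\ell)=\log u(\rho)$ for all characters $\rho$. Then $\ell$ vanishes modulo $z$. Note that $\varphi$ kills every element that vanishes modulo $z$.

We shall use the following remark twice. If $\ell'\in O[\Conj W]$ vanishes modulo $z$, then $\ell'=\log x$ for a unit $x$ such that $\Det x$ is trivial on $G/\langle z\rangle$. Indeed, $\ell'$ dies in $O[W^{\ab}]$, so $\ell'=\Gamma_W(x)$ for some $x$. Modulo $z$, the element $x$ is in the kernel of the integral logarithm. After multiplying $x$ by an element of $\mu(O)\times W$, we may thus assume that $\Det x$ is trivial on $G/\langle z\rangle$. Then $\varphi(\log x)=0$, and so $\log x=\ell'$.

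Let $h\in W$ be non-central, with centralizer $U$. The logarithm of $u|_U$ is $\Tr_U\ell$, where $\Tr_U[y]=\sum[x^{-1}yx]$ and the sum is over the $x\in W/U$ with $x^{-1}yx\in U$. By induction $u|_U=\Det x_U$ for a unit $x_U$. Since $\Tr_U\ell$ vanishes modulo $z$, it equals $\Gamma_U(x_U)$ and is integral. The coefficient of $[h]$ in $\Tr_U\ell$ is the coefficient of $[h]$ in $\ell$. Hence the non-central part of $\ell$ is integral. It vanishes modulo $z$, so the remark allows us to remove it.

Now $\ell$ is supported on the centre $Z$ of $W$. For $U\supsetneq Z$ we have $u_U\equiv1$ modulo $z-1$, and $\Ver_U^Zz=z^{[U:Z]}=1$. So all marks of $m(u)-1\in B(W/Z,Z\times W')$ vanish, except for $u_Z-1$. By \eqref{CF}, $u_Z\equiv1$ modulo $[W:Z]$. As $\log u_Z=[W:Z]\,\ell$, the element $\ell$ is integral. By the remark we may assume $\ell=0$.

For $U\ni z$, the unit $u_U$ now has finite order and is $1$ modulo $z-1$. So in each factor of $O$ it is a power of $z$. We show by descending induction that $u_U=1$. This holds for $U=W$, because $z\in[W,W]$. Otherwise let $V\supset U$ have index $p$, so that $u_V=1$. Apply (b) and \eqref{CF} to $U^{\ab}\subset V/[U,U]$. They give $u_U\equiv1$ modulo $p$, whence $u_U=1$. Every irreducible character of $W$ is induced from a linear character of a subgroup containing $z$. Therefore $u=1$.

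\emph{Step 2: arbitrary groups.} By (a) and Brauer induction, $u$ is Galois equivariant and its values are units. Let $O$ be unramified over $\Zp$, and let it contain the roots of unity whose order is prime to $p$ and divides $|G|$.

The kernel of the decomposition map is generated by the elements $\Ind(\chi-\chi')$ with $\chi,\chi'$ congruent linear characters \cite[Proposition 1.8]{De}. By (a), the reduction of $u(\rho)$ thus depends only on the Brauer character of $\rho$. Now $O[G]^\times$ surjects onto the units of the split semisimple quotient of $O[G]$. So there is $x\in O[G]^\times$ such that the values of $u'=u/\Det x$ are principal units.

By the induction theorem over $O[1/p]$ \cite[\S12.6]{Se}, some integer $j$ prime to $p$ equals $\sum_E\Ind_E^G\phi_E$, with $E$ $p$-elementary and $\phi_E$ a virtual $O[E]$-lattice. Then
\[
u'(\rho)^j=\prod_Eu'|_E(\phi_E\cdot\rho|_E).
\]
By Step 1, $u'|_E\in\Det O[E]^\times$. Tensoring with a lattice and extending scalars to $O[G]$ both act on $K_1$, so $u'^j\in\Det O[G]^\times$. This group is closed and $u'$ lies in a pro-$p$ group. Hence $u'$, and with it $u$, lies in $\Det O[G]^\times$. By Taylor's fixed point theorem \cite[Chapter 8]{Ta}, the Galois equivariant elements of $\Det O[G]^\times$ lie in $\Det\Zp[G]^\times$.
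\end{proof}

\section{Congruences among abelian $p$-adic zeta pseudomeasures}

We recall two results of Deligne and Ribet \cite[(0.3), (6.1)]{DR}, in the form given in \cite{RW1,RW2}. For a Hilbert modular form $\mathcal E$ of weight $k$ on a group $\Gamma_{00}(\mathfrak f)$ and a finite id\`ele $\alpha$, put $\mathcal E(\alpha)=N(\alpha_p)^{-k}\,\mathcal E|\mathrm{diag}(\alpha,\alpha^{-1})$.
\begin{itemize}
\item[(DR1)] Let $\varepsilon\colon U^{\ab}\to\Q$ be locally constant, and let $k\geq4$ be even and divisible by $p-1$. There is such a form $G_{k,\varepsilon}$ over $F_U$ with expansion
\[
\int\varepsilon\kappa^kd\lambda_U+\sum_{\nu\gg0}\ \sum_{\mathfrak a\ni\nu}\varepsilon(\mathfrak a)N\mathfrak a^{k-1}q^\nu .
\]
Here $\mathfrak a$ runs over the integral ideals prime to $\Sigma$. The constant term of $G_{k,\varepsilon}(\alpha)$ is $\int\varepsilon\kappa^kd(h\lambda_U)$, where $h\in U^{\ab}$ corresponds to $\alpha$ under reciprocity.
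\item[(DR2)] If $\mathcal E$ has rational coefficients and the non-constant ones lie in $\Zp$, then the constant term of $\mathcal E-\mathcal E(\alpha)$ lies in $\Zp$.
\end{itemize}

\begin{prop}\label{eis}
Let $G$ be admissible, and let $A$ be an abelian open normal subgroup such that $Q=G/A$ is a $p$-group. For every $g\in G$, the vector with components $\beta_{U/A}=\Ver_U^A\bigl((1-\Ver_G^Ug)\lambda_U\bigr)$ lies in $B(Q,A)$.
\end{prop}

\begin{proof}
Fix $k$ as in (DR1). Multiplication of measures by a continuous $Q$-invariant function $A\to\Zp$ preserves $B(Q,A)$. So it suffices to treat $\kappa^k\beta$. Let $\varepsilon_H\colon A\to\Q$ $(H\leq Q)$ be locally constant functions such that the functional $(m_H)\mapsto\sum_H\int\varepsilon_H\,dm_H$ is $\Zp$-valued on $B(Q,A)$. Such functionals detect membership in $B(Q,A)$. We must therefore show that $\sum_H\int\varepsilon_H\kappa^kd\beta_H\in\Zp$.

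Put $L=F_A$. For $H=U/A$, restrict $G_{k|H|,\,\varepsilon_H\circ\Ver}$ from $L^H$ to $F$, and multiply its variable by $|H|$. Let $\mathcal E$ be the sum of the resulting forms. It has weight $k|Q|$ on some $\Gamma_{00}(\mathfrak f)$. Both operations commute with $\mathrm{diag}(\alpha,\alpha^{-1})$ for id\`eles $\alpha$ of $F$, and inclusion of id\`eles corresponds to transfer. Also $\kappa\circ\Ver_U^A=\kappa^{|H|}$. So if $\alpha$ corresponds to $g$, the sum in question is the constant term of $\mathcal E-\mathcal E(\alpha)$.

By (DR2), it remains to examine the coefficient of $\mathcal E$ at $\mu\gg0$. Let $\Omega$ be the finite $Q$-set of pairs $(\mathfrak b,\nu)$, where $\mathfrak b\subseteq\mathcal O_L$ is prime to $\Sigma$, $0\ll\nu\in\mathfrak b$ and $\Tr_{L/F}\nu=\mu$. As $L/F$ is unramified outside $\Sigma$, the $H$-fixed pairs are exactly those coming from $L^H$. The coefficient is therefore
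\[
\sum_{H}\ \sum_{(\mathfrak b,\nu)\in\Omega^H}\varepsilon_H(\mathfrak b)\,N\mathfrak b^{\,k}\,N\mathfrak b^{-1/|H|}.
\]
Consider the orbit of a pair with stabilizer $Q'$. For $H\leq Q'$, the last factor is $a^{[Q':H]}$ with $a=N\mathfrak b^{-1/|Q'|}\in\Zp^\times$. If $a'$ is a positive integer, then $a'^{[Q':H]}$ is the number of $H$-fixed maps $Q'\to\{1,\dots,a'\}$. Give these maps the Artin symbol of $\mathfrak b$ as weight, induce to $Q$, and let $a'\to a$. This shows that the contribution of the orbit is the value of our functional on an element of $B(Q,A)$. It thus lies in $\Zp$.
\end{proof}

\section{Tame deformations modulo $p$}

Let $\FF$ be a finite field of characteristic $p$, and put $\Bbbk=\FF((T))$. Let $\phi\colon\Pi\to\Bbbk^\times$ be the product of a character $\Pi\to\FF^\times$ and the tautological character of $\Gamma$. Assume that the $\Sigma$-class group of $F$ is trivial, and put $r=\dim H^1(\Pi,\Bbbk(\phi))$.

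\begin{prop}\label{key}
Suppose $p^m>r+1$. There are $\Sigma'\supseteq\Sigma$ and a homomorphism $\pi\colon\Pi_{\Sigma'}\to\Delta=(\Z/p^m)^s$, for some $s$, with the following property. Let $\Theta$ be a matrix as in Lemma \ref{pres}, for $\Sigma'$ and an admissible group through which $\phi$ and $\pi$ factor. Then $\det(\phi\pi)(\Theta)\notin\mathfrak a^{r+1}$, where $\mathfrak a$ is the augmentation ideal of $\Bbbk[\Delta]$.
\end{prop}

The point is that $r$ does not depend on $m$.

\begin{proof}
Put $V=H^1(\Pi,\Bbbk(\phi))$ and $V'=\Sha^1(\Bbbk(\phi^{-1})(1))$. The space $V$ is the Selmer group with no condition at $\Sigma$ and the zero condition at infinity, and $V'$ is its dual Selmer group. Apply the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} to $(\FF[T]/T^j)(\phi)$. The Euler characteristics at $p$ cancel the terms at infinity, and the remaining terms are bounded in $j$. Hence $\dim V'=r$. By Proposition \ref{facts} (3), $V$ does not change when $\Sigma$ is enlarged.

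\emph{A family of pairings.} Choose cocycles representing $a\in V$ and $b\in V'$, linearly in $a$ and $b$. The class $a\cup b\in H^2(\GG,\mu_p)\otimes\Bbbk$ is locally trivial at $\Sigma$ and at infinity. It vanishes by the hypothesis on the class group. Write $a\cup b=de$, with $e$ bilinear in $(a,b)$.

At each finite prime $v$ the character $\phi$ has infinite order, and $b=d\beta_v$ locally for a unique $\beta_v$. Then $e_v=e+a\cup\beta_v$ is a local cocycle with values in $\Bbbk(1)$. It is unramified if $v\notin\Sigma$. For $\eta\in\Hom(\Pi_{\Sigma'},\FF_p)\otimes\Bbbk$, put
\[
\Phi_\eta(a,b)=\sum_{v\nmid\infty}\mathrm{inv}_v(\eta\cup e_v)\in\Bbbk .
\]
Suppose $\eta\cup a=dy$ on $\Pi_{\Sigma'}$. Then $y\cup b+\eta\cup e$ is a global $2$-cocycle. It vanishes at infinity, and at a finite $v$ it is cohomologous to $\eta\cup e_v$. By the reciprocity law,
\begin{equation}\label{cup}
\eta\cup a=0\ \Longrightarrow\ \Phi_\eta(a,\cdot)=0 .
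\end{equation}

\emph{Non-degeneracy.} Let $E$ be generated over $F$ by the $p^m$-th roots of all $\Sigma$-units. Suppose that $\q\notin\Sigma$ splits in $E$. By class field theory there is a character $\Pi_{\Sigma\cup\{\q\}}\to\Z/p^m$ that is totally ramified at $\q$ and split at $\Sigma$. Let $\eta_\q$ be its reduction modulo $p$. Then $\Phi_{\eta_\q}(a,b)$ is a non-zero multiple of
\[
e_\q(\sigma_\q)=e(\sigma_\q)+\frac{a(\sigma_\q)b(\sigma_\q)}{1-\phi(\sigma_\q)} .
\]

Suppose that this vanishes for all such $\q$. By Chebotarev's theorem and continuity, $(1-\phi)e+ab=0$ on $G_E$. On $G_{EF^{\cyc}}\cap\ker\phi$, the functions $a$ and $b$ are then homomorphisms whose product is zero. A group is not the union of two proper subgroups, so one of them vanishes there. The quotient of $G_F$ by this subgroup has a central element that acts non-trivially on both coefficient modules. Hence $a=0$ or $b=0$.

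Choose $\eta=\sum_{i=1}^sc_i\eta_{\q_i}$, with $c_i\in\Bbbk$, such that $\Phi_\eta$ has maximal rank. Suppose it had non-zero $a$ and $b$ in its left and right kernels. Adding a general multiple of some $\eta_\q$ with $\Phi_{\eta_\q}(a,b)\neq0$ would then raise the rank. So $\Phi_\eta$ is non-degenerate. By \eqref{cup}, cup product with $\eta$ is injective on $V$.

\emph{The determinant.} Let $\Sigma'=\Sigma\cup\{\q_1,\dots,\q_s\}$, and let $\pi$ be the product of the characters attached to the $\q_i$. Map $\Bbbk[\Delta]$ to $\Bbbk[x]/x^{p^m}$ by sending the $i$-th generator to $1+c_ix$. Then $\Theta$ becomes $\Theta_0+x\Theta_1+\cdots$.

The kernel of $\Theta_0$ on columns consists of the cocycles that vanish at $g$, so it is $V$. A cocycle $a$ lifts modulo $x^2$ only if $\eta\cup a=0$. Therefore $\Theta_1$ maps $\ker\Theta_0$ isomorphically onto $\mathrm{coker}\,\Theta_0$, and the determinant has order exactly $r$ in $x$.
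\end{proof}

\section{Proof of the main conjecture}

\subsection{Congruences for the units}

Choose $\Theta$ and $g$ as in Lemma \ref{pres}. By Theorem \ref{abelian}, (F1) and (F2), there are units $u_U\in\La(U^{\ab})^\times$ with
\begin{equation}\label{units}
\theta_U(1-g)\,\lambda_U=u_U\,\theta_U(\Theta).
\end{equation}
For an Artin character $\rho=\sum a_i\Ind_{U_i}^G\chi_i$, put $u(\rho)=\prod\chi_i(u_{U_i})^{a_i}$. This is well defined. Indeed, if $\rho=0$, the Artin formalism gives $\prod\chi_i\kappa^k(u_{U_i})^{a_i}=1$ for almost all $k$ as in \eqref{interp}, and we may let $k\to0$ $p$-adically.

By \eqref{char} and (F1)--(F3), the restriction of $u$ to a finite subquotient $E$ depends, modulo $\Det\Zp[E]^\times$, only on the corresponding extension of number fields.

\begin{prop}\label{cancel}
On every finite quotient of $G$, the function $u$ satisfies condition \textup{(b)} of Theorem \ref{crit}.
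\end{prop}

\begin{proof}
After changing the base field, we may assume that $E$ is a quotient of $\Pi$. Enlarge $\Sigma$ so that the $\Sigma$-class group is trivial. Put $Q=E/A$, $B=B(Q,A)$ and $\widetilde B=\prod_H\Zp[A]$. Fix $j\geq1$ and a maximal ideal $\mathfrak m$ of $B$. It suffices to show that $m(u)$ vanishes in the finite module
\[
M=\bigl(\widetilde B/(B+p^j\widetilde B)\bigr)_{\mathfrak m}.
\]
By Lemma \ref{wall}, this assertion is independent of the admissible pair and the matrix used to define $u$.

As $\widetilde B$ is finite over $B$, the ideal $\mathfrak m$ is the kernel of $\chi_0\circ m_H$ for some $H$ and some character $\chi_0\colon A\to\FF^\times$. The group $Q$ fixes the prime-to-$p$ part of $A$, so it fixes $\chi_0$. Non-trivial orbits have length divisible by $p$. Hence $\chi_0\circ m_H$ is independent of $H$, and we take $H=Q$. Let $\chi\colon E\to\FF^\times$ satisfy $\chi^{|Q|}=\chi_0\circ\Ver_E^A$, and let $\phi$ and $r$ be attached to $\chi$ as in \S4. Let $l$ be the length of $M$. Put $b=|Q|r$ and $\nu=lb+1$.

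Apply Proposition \ref{key} with $m$ so large that $p^m>\nu+b$ and $p^j\mid\binom{p^m}{i}$ for $0<i<\nu$. Then $(\Z/p^j)[\Delta]/\mathfrak a^\nu$ is a polynomial ring truncated in degree $\nu$; here $\mathfrak a$ again denotes the augmentation ideal.

Put $D=\Gamma\times\Delta$. Let $G'$ be the image of $\Pi_{\Sigma'}$ in $E\times D$, and put $A'=G'\cap(A\times D)$. Form $\Theta'$ and $u'$ for $(G',\Sigma')$. Put
\[
w=(1-\Ver_{G'}^{A'}g)\,m(\Theta')\in B(Q,A')\subseteq B[[D]] .
\]
By \eqref{units}, $w\,m(u')=m(1-g)\,\beta$, with $\beta$ as in Proposition \ref{eis}. So $w\,m(u')\in B[[D]]$. Thus $w$ kills the image $y$ of $m(u')$ in $M((T))[\Delta]$.

Modulo $\mathfrak m$, the element $w$ is the $|Q|$-th power of $(1-\phi\pi(g))\det(\phi\pi)(\Theta')$. Since $\phi(g)\neq1$, it does not lie in $\mathfrak a^{b+1}$. Let $M=M_0\supset\dots\supset M_l=0$ be a composition series. We claim that, modulo $\mathfrak a^{\nu-ib}$, the coefficients of $y$ lie in $M_i((T))$.

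Suppose this holds for $i$. The image of $y$ with coefficients in $(M_i/M_{i+1})((T))$ is a polynomial over a field, truncated in degree $\nu-ib$. It is killed by a polynomial of order at most $b$. So it vanishes modulo $\mathfrak a^{\nu-(i+1)b}$, which is the claim for $i+1$.

For $i=l$ we get $y\equiv0$ modulo $\mathfrak a$. Now $M[[T]]$ injects into $M((T))$, and setting $T=0$ finishes the proof.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{crit} and Proposition \ref{cancel}, $u$ is the determinant of a unit on each finite quotient of $G$. These units lift to the compact group $\La^\times$. Hence $u=\Det x$ for some $x\in\La^\times$, that is, $\theta_U(x)=u_U$ for all $U$.

Let $\xi$ be the element \eqref{char}. By \eqref{units}, it satisfies \eqref{interp} for the representations induced from linear characters. These $L$-values are non-zero, so Brauer induction gives \eqref{interp} in general. This proves (1).

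The trivializations that satisfy \eqref{interp} therefore form a non-empty torsor under the profinite group $SK(G)=\varprojlim SK_1(\Zp[G/U])$. Under (F1) and (F3), these torsors form an inverse system of compact sets. Its limit is a non-empty torsor under $\varprojlim_GSK(G)$.

By \cite[Corollary 2.4]{Wi}, which includes $p=2$, every one-dimensional admissible extension has a finite totally real extension, Galois over $F$ with group $G'$, such that $SK(G')\to SK(G)$ is trivial. Every admissible group is the limit of its one-dimensional admissible quotients. Hence $\varprojlim_GSK(G)=1$, which proves (2).
\end{proof}

\section{Derivatives of the zeta function and the Iwasawa module}

In this section $p$ is odd. We apply \S1 to $F^\infty/K$, so $\GG$ and $\Pi$ now refer to $K$. Choose $g$ with $\psi(g)=\gamma$. Then $Y=X$, and likewise for every larger $\Sigma$. By Theorem \ref{abelian}, we can choose generators $x_1,\dots,x_d$ of $X$ and a presentation matrix $\Theta$ over $R$ with $\det\Theta=f$. Put
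\[
X^*=H^2(\GG,R)=\Ext^1_R(X,R)=R^d/\Theta R^d\quad(\text{columns}).
\]
The pairing $\langle v,u\rangle=v\Theta^{-1}u$ identifies $X^*$ with $\Hom_R(X,f^{-1}R/R)$.

\subsection{The local submodule}

For $v\in\Sigma$, let $X_v=H_1(K_v,R)$ be the semi-local Iwasawa module and $P_v$ its $R$-torsion submodule. The module $P_v$ is the sum of one copy of $\Zp(1)$ for each $w\mid v$ with $\mu_p\subset F^\infty_w$ \cite[\S11.2]{NSW}. By definition, $P$ is the image of $\bigoplus_vP_v$ in $X$.

\begin{lem}\label{local}
The module $\bX$ has a square presentation over $R$, and $\bX^*:=\Ext^1_R(\bX,R)$ equals $\Sha^2(R)\subseteq X^*$.
\end{lem}

\begin{proof}
By local duality, $H^2(K_v,R)=\Ext^1(X_v,R)$ is $\Zp$-free. Its map to $\Ext^1(P_v,R)$ is surjective with finite kernel, hence bijective. Since $H^0(K,R^\vee(1))=0$, the Poitou--Tate sequence shows that $X^*\to\bigoplus_v\Ext^1(P_v,R)$ is surjective with kernel $\Sha^2(R)$. This map factors through the submodule $\Ext^1(P,R)$. The long exact sequence now gives $\bX^*=\Sha^2(R)$ and $\Ext^2(\bX,R)=0$. So the torsion module $\bX$ has projective dimension at most one.
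\end{proof}

In particular, the pairing between $\bX$ and $\bX^*$ is non-degenerate on both sides.

\subsection{Bordered determinants}

Consider a tame system of level $m$, and put $\Sigma'=\Sigma\cup\{\q_1,\dots,\q_s\}$. Necessarily $N\q_i\equiv1$ modulo $p^m$. Write $\tau_i=\tau_{\q_i}$. After multiplying by powers of the $\tau_j$, we may assume that all $\eta_j$ vanish on the Frobenius elements $\sigma_i$, on a lift of $g$, and on lifts of the $x_k$ to $X_{\Sigma'}$. By Proposition \ref{facts} (3), these lifts and the $\tau_i$ generate $X_{\Sigma'}$, with presentation matrix
\begin{equation}\label{border}
\begin{pmatrix}\Theta&u\\0&\mathrm{diag}(\psi(\sigma_i)-N\q_i)\end{pmatrix}.
\end{equation}
Let the rows of $(v\ \ w)$ express the $[\sigma_i]$ in these generators. Applying the $\eta_j$ shows that $u\equiv0$ and $w\equiv0$ modulo $(t,p^m)$.

Put $\Psi=\psi\prod(1+\epsilon_i\eta_i)$, a character with values in $(R/p^m)[\epsilon_1,\dots,\epsilon_s]/(\epsilon_i^2)$. The integral in \eqref{delta} is, by definition, the coefficient of $\epsilon_1\cdots\epsilon_s$ in $\Psi(\lambda)=-t^{-1}\Psi((1-g)\lambda)$.

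\begin{lem}\label{det}
Take a sequence of tame systems of length $s$ with $m\to\infty$, along which $u,v,w$ converge, say to $tu',v,tw'$. Then the derivatives converge to
\[
\det\begin{pmatrix}\Theta&u'\\v&w'\end{pmatrix}=f\cdot\det(w'-v\Theta^{-1}u').
\]
\end{lem}

\begin{proof}
Let $G'=\Gal(F^\infty/K)\times(\Z/p^m)^s$ be the group cut out by $\psi$ and the $\eta_i$. Let $Y'$ be its module for $\Sigma'$. By Lemma \ref{pres} and Nakayama's lemma, our generators lift to generators of $Y'$. Moreover, any relations among them that lift the rows of \eqref{border} form a presentation matrix $\Theta'$.

For the last $s$ rows we take the tame relations $[\sigma_i\tau_i\sigma_i^{-1}]-[\tau_i^{N\q_i}]$. Under $\Psi$ they become
\[
e_i[\tau_i]-\epsilon_i[\sigma_i],\qquad e_i=\psi(\sigma_i)-1 .
\]
Modulo the $e_i$, the $i$-th of these rows is divisible by $\epsilon_i$. Therefore
\[
\det\Psi(\Theta')\equiv(-1)^s\epsilon_1\cdots\epsilon_s\det\begin{pmatrix}\Theta&u\\v&w\end{pmatrix}\pmod{e_1,\dots,e_s}.
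\]

By Theorem \ref{abelian}, $(1-g)\lambda$ is a unit multiple of $\det\Theta'$. Under $\psi$ these two elements become $-f\prod(1-\psi(\sigma_i)/N\q_i)$ and $f\prod(\psi(\sigma_i)-N\q_i)$. So the unit becomes $-(-1)^s$ modulo $p^m$. Hence $t^s\delta(\eta_1,\dots,\eta_s)$ is congruent to the last determinant modulo $(p^m,e_1,\dots,e_s)$. Finally $e_i\to0$, because $N\q_i\to1$.
\end{proof}

The $i$-th row of $v$ represents the limit of $[\sigma_i]$ in $X$. It remains to identify the columns of $u'$. Each of them involves only one pair $(\q_i,\eta_i)$.

\subsection{The columns}

Put $\XX=H^1(\GG,R^\vee(1))^\vee$. For a finite quotient ring $M$ of $R$ we have $\XX\otimes M=H^1(\GG,M^\vee(1))^\vee$, because complex conjugation acts on $R^\vee(1)$ by $-1$.

For $\sigma\in N_0:=G_{K(\mu_{p^\infty})}$, define $\cl(\sigma)\in\XX$ by $b\mapsto b(\sigma)(1)$. This is a homomorphism, and
\begin{equation}\label{conj}
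\cl(h\sigma h^{-1})=\kappa(h)\psi(h)^{-1}\cl(\sigma)\qquad(h\in G_K).
\end{equation}
So its image is an $R$-submodule. Restriction of classes to $N_0$ is injective, again by complex conjugation. Hence $\cl(N_0)=\XX$.

Kummer theory gives $\cl(N)\subseteq t\XX$. Conversely, $N$ contains the elements $h\sigma h^{-1}\sigma^{-\kappa(h)}$, so \eqref{conj} gives
\begin{equation}\label{clN}
\cl(N)=t\XX .
\end{equation}

Call a prime $\q\notin\Sigma$ \emph{$M$-split} if $\sigma_\q$ acts trivially on $M$ and on $M^\vee(1)$. Evaluation at $\sigma_\q$ then gives a class $\cl(\q)\in\XX\otimes M$. By Chebotarev's theorem, every class occurs infinitely often. The column in \eqref{border} gives a well-defined class $u(\q)\in X^*\otimes M=H^2(\GG,M)$.

Let the $\q_i$ be distinct $M$-split primes, and let $c_i\in M$. Consider cocycles $z\colon\GG_{\Sigma\cup\{\q_i\}}\to M$ with $z(\tau_{\q_i})=c_i$. Poitou--Tate duality \cite[Theorem 2.3.4]{MR} says:
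\begin{itemize}
\item[(PT1)] Such a $z$ exists if and only if $\sum c_i\cl(\q_i)$ vanishes on $\Sha^1(M^\vee(1))$.
\item[(PT2)] There is such a $z$ that is locally trivial at $\Sigma$ if and only if $\sum c_i\cl(\q_i)=0$.
\end{itemize}

\begin{lem}\label{col}
There is a surjective $R$-linear map $\mathfrak u\colon\XX\to\bX^*$ with the following property. Suppose that $s=1$ in Lemma \ref{det} and that $\sigma_\q\to\sigma$ in $\GG$. Then $\cl(\sigma)\in t\XX$, and the class of $u'$ is $\mathfrak u(y)$ for every $y$ with $ty=\cl(\sigma)$.
\end{lem}

\begin{proof}
In (PT1) we may arrange $z(g)=0$, by adding a cocycle inflated from $\Gal(F^\infty/K)$. So by \eqref{border}, $z$ exists if and only if $\sum c_iu(\q_i)=0$. Comparing this with (PT1), we see that $\cl(\q)\mapsto u(\q)$ defines a linear map $\XX\otimes M\to H^2(\GG,M)$. Its image has the order of $\Sha^1(M^\vee(1))$, which is the order of $\Sha^2(M)$. By \eqref{border}, $u(\q)$ dies in $H^2(\GG_{\Sigma\cup\{\q\}},M)$, so it is locally trivial at $\Sigma$. The image is therefore $\Sha^2(M)$. Passing to the limit over $M$ and using Lemma \ref{local}, we obtain $\mathfrak u$.

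Applying (PT2) to the characters $\eta$ gives $\cl(\sigma)\in t\XX$. Let $ty=\cl(\sigma)$, and take $M=R/(p^k,t^k)$. For large $m$, the prime $\q$ is $M$-split with $\cl(\q)=ty$, and $u=tu'$ in $M^d$. Choose another $M$-split prime $\mathfrak r$ with $\cl(\mathfrak r)=y$. By (PT2) there is a cocycle $z$, locally trivial at $\Sigma$, with $z(\tau_\q)=1$ and $z(\tau_{\mathfrak r})=-t$.

Modulo $t$, the cocycle $z$ differs from $\eta$ by a character of the class group of $K$. Let $p^c$ kill the $p$-part of that group, and reduce to $M'=R/(p^{k-c},t^k)$. Then $z\equiv\eta$ modulo $t$. In particular $z(g)\in tM'$, so we can arrange $z(g)=0$ by adding a coboundary. Similarly, the values of $z$ on the lifted generators form a column $tz'$. The first $d$ relations of $X_{\Sigma\cup\{\q,\mathfrak r\}}$ give
\[
t\,\Theta z'+t\,u'-t\,u(\mathfrak r)=0\quad\text{in }M'^d .
\]
Thus $u'=\mathfrak u(y)$ in $X^*/(p^{k-c},t^{k-1})$. Now let $k\to\infty$.
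\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) Let $\sigma\in N$. By Chebotarev's theorem, \eqref{clN} and (PT2) for $M=\Z/p^m$, there are tame systems as required. By compactness, every such sequence has a subsequence to which Lemmas \ref{det} and \ref{col} apply. In particular, $y(\sigma)=\mathfrak u(t^{-1}\cl(\sigma))$ is well defined. By \eqref{clN}, $y$ is a surjective homomorphism $N\to\bX^*$. Let $x(\sigma)$ be the image of $\sigma$ in $\bX$. By the two lemmas, all limit points of the derivatives have the same class modulo $fR$, namely
\begin{equation}\label{link}
\delta(\sigma)=-f\,\langle x(\sigma),y(\sigma)\rangle .
\end{equation}

Complex conjugation acts by $-1$ on $N_0/N$, and $[K(\mu_{p^\infty}):F^\infty]$ is prime to $p$. So $N$ surjects onto the Galois group of every totally real abelian pro-$p$ extension of $F^\infty$, and in particular onto $X$. Complex conjugation fixes $x$, and by \eqref{conj} it changes the sign of $y$. Since $p$ is odd, the map
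\begin{equation}\label{onto}
(x,y)\colon N\longrightarrow\bX\times\bX^*
\end{equation}
is surjective.

By \eqref{link} and the non-degeneracy of the pairing, the kernel of \eqref{onto} is exactly $N^\delta$. So $N/N^\delta$ is abelian, and $x$ identifies its plus part with $\bX$. Conjugating a tame system by $h\in G_F$ only rescales the tame generator by $\kappa(h)^{\pm1}$, because $\Gal(F^\infty/K)$ is central in $G$. It therefore multiplies $\delta$ by a unit, and $N^\delta$ is normal in $G_F$. Finally $x$ is $G_F$-equivariant, so the isomorphism is $\La$-linear.

(2) Let $\overline\Theta$ be a square presentation matrix of $\bX$, of size $\bar d$ and with determinant $f/f_P$. By Lemmas \ref{det} and \ref{col}, every limit point of length $s$ has the form $f\det\mathcal A$, where $\mathcal A_{ij}\equiv-\langle a_i,b_j\rangle$ modulo $R$ for some $a_i\in\bX$ and $b_j\in\bX^*$. In other words, it equals
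\begin{equation}\label{last}
f_P\det\begin{pmatrix}\overline\Theta&\bar u\\ \bar v&\bar w\end{pmatrix},
\end{equation}
where the rows of $\bar v$ represent the $a_i$, the columns of $\bar u$ represent the $b_j$, and $\bar w$ has entries in $R$. This lies in $f_P\Fitt_s(\bX)$.

Conversely, we show that all choices of $a_i$ and $b_i$ occur. Fix $\sigma_i\in N$ mapping to $(a_i,b_i)$. For each $m$ we choose $\q_1,\dots,\q_s$ successively, with Frobenius elements as close to the $\sigma_i$ in $X$ and $\XX$ as we wish.

Suppose the pairs $(\q_i,\eta_i)$ have been chosen for $i<j$. These $\eta_i$ are totally ramified at distinct primes outside $\Sigma$. So the argument for \eqref{onto} gives $\sigma_j'\in N$ with the same images as $\sigma_j$ in $X$ and $\XX$, and with $\eta_i(\sigma_j')=0$ for $i<j$. Take $\q_j$ with Frobenius element close to $\sigma_j'$. Then the earlier $\eta_i$ split at $\q_j$. Since $\sigma_j'$ kills every Kummer class from $K$, we may apply (PT2) to $\Sigma\cup\{\q_1,\dots,\q_{j-1}\}$ and $M=\Z/p^m$. This provides $\eta_j$.

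Suppose $1\leq s\leq\bar d$, and take the rows of $\bar v$ and the columns of $\bar u$ among the standard basis vectors. Modulo $\Fitt_{s-1}(\bX)$ and up to sign, the determinant in \eqref{last} is then any prescribed minor of $\overline\Theta$ of size $\bar d-s$. The assertion is clear for $s=0$, so it follows for $s\leq\bar d$ by induction. For larger $s$, both ideals equal $f_PR$.
\end{proof}

\end{document}
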